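\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathcal X}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathcal C}
\newcommand{\E}{\mathcal E}

\title{Ergodic Hamiltonian diffeomorphisms in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed connected symplectic $4$--manifold carries a $C^\infty$ Hamiltonian diffeomorphism which is ergodic and has positive metric entropy. It can be chosen arbitrarily close to the identity. The construction suspends a family of linked twist maps of a surface to an autonomous Hamiltonian which is ergodic on each of its regular levels, and these levels fill the whole volume. A perturbation along one family of homoclinic orbits then removes the last integral.
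\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\omega)$ be a closed connected symplectic manifold. A function $H$, possibly depending on time, defines a vector field by $\iota_{X_H}\omega=-dH$, and the time $1$ maps of these fields are the Hamiltonian diffeomorphisms. They preserve the Liouville measure, to which the words \emph{ergodic}, \emph{entropy} and \emph{almost every} will refer. Smooth means $C^\infty$.

We ask whether $M$ must carry an ergodic Hamiltonian diffeomorphism. By KAM theory ergodicity fails on a nonempty open set of such maps, so one cannot expect a generic map to be an example.

For surfaces, Katok \cite{K2} constructed area preserving Bernoulli diffeomorphisms. We settle the question in dimension $4$. One step resembles the suspension principle of Buse and Hind \cite[Section 2.1]{BH}. They turn a family of Hamiltonians into a single Hamiltonian in higher dimension by letting the parameter be an integral of the motion. Their purpose was to pass from low dimensional embeddings to volume filling embeddings in higher dimension. We need the following analogue, in which the integral is the energy.

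\begin{proposition}\label{susp}
Let $(S,d\alpha)$ be an exact symplectic surface, define $Z$ by $\iota_Zd\alpha=\alpha$, and let $J$ be an open interval. Give $S\times J\times(0,1)$ the coordinates $(w,t,c)$ and the form $d(c\alpha)+dc\wedge dt$. Let $k(w,t,c)$ vanish for $t$ near the ends of $J$ and generate, for each $c$, an isotopy of $S$ ending at $\phi_c$. Suppose that $ck\to0$ as $(w,c)$ leaves the compact subsets of $S\times(0,1)$, and that
\[|k+c\,\partial_ck-Zk|\le\tfrac12 .\]
Then there is a diffeomorphism $\Psi$ of $S\times J\times(0,1)$, equal to the identity where $k=0$, such that for each $c$ the holonomy of the characteristics of $\Psi(S\times J\times\{c\})$ is $\phi_c$.
\end{proposition}

We apply this inside an explicit open set of full volume and obtain the following.

\begin{theorem}\label{auto}
Every closed connected symplectic $4$--manifold carries a smooth function $H$, with critical set of measure zero, whose flow is ergodic on every regular level.
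\end{theorem}

The time $1$ map of $H$ still has the integral $H$. Our main result is that this integral can be removed.

\begin{theorem}\label{main}
Every closed connected symplectic $4$--manifold carries smooth Hamiltonian diffeomorphisms, arbitrarily $C^\infty$--close to the identity, which are ergodic and have positive metric entropy.
\end{theorem}

There is no assumption on the topology of $M$ or on the class $[\omega]$. The case of $\mathbb{CP}^2$ has a consequence for the ball.

\begin{corollary}\label{ball}
The closed ball in $\R^4$ carries an ergodic Hamiltonian diffeomorphism of positive entropy which is infinitely tangent to the identity along the boundary.
\end{corollary}

The volume preserving problem has long been understood. Every closed connected manifold of dimension at least two has a Bernoulli diffeomorphism by Brin, Feldman and Katok \cite{BFK}, and one with nonzero exponents by Dolgopyat and Pesin \cite{DP}. These proofs transplant a model from a ball by Moser's theorem, which does not respect symplectic forms above dimension two. On the symplectic side, Katok \cite{K1} perturbed degenerate integrable systems to flows which are ergodic on their energy levels, and Polterovich \cite{Po} constructed strictly ergodic Hamiltonian loops. Le Roux and Seyfaddini \cite{LS} found ergodic Hamiltonian diffeomorphisms on all closed toric manifolds. To our knowledge, ergodic Hamiltonian diffeomorphisms in dimension $4$ were previously known only on manifolds with a special structure, such as a circle action or a product decomposition. For comparison, a $C^1$--generic symplectomorphism of $\mathbb{CP}^2$ has zero entropy \cite{ACW}.

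The perturbation in Theorem \ref{main} is of the kind used in Arnold diffusion, where it is described by the scattering map \cite{DLS}. Related perturbations give stable ergodicity for partially hyperbolic products \cite{SW}, and transitivity or ergodicity on normally hyperbolic laminations \cite{NP,Pa}. Our ergodicity argument extends the criterion of Rodriguez Hertz, Rodriguez Hertz, Tahzibi and Ures \cite{RRTU} from a hyperbolic periodic point to a normally hyperbolic cylinder. It needs no information on the two central exponents.

\subsubsection*{Outline of the paper}
Section \ref{sec2} contains the suspension construction and the proof of Theorem \ref{auto}. In Section \ref{sec3} we perturb the time $1$ map and show that almost every point is homoclinically related to one invariant cylinder. Theorem \ref{main} is deduced in Section \ref{sec4}.

\section{Suspending linked twist maps}\label{sec2}

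\subsection{The construction}

The plan is to fill $M$ with a family of hypersurfaces whose return maps twist a collection of annuli. We then bend each hypersurface so as to add a twist of one further annulus, which crosses all the others. The bent hypersurfaces must remain disjoint, and Proposition \ref{susp} ensures this.

\begin{proof}[Proof of Proposition \ref{susp}]
The field $W=\partial_c-Z/c$ satisfies $\iota_W\omega=dt$. Put $e=-ck$, so that $|We|\le\frac12$. Parametrize a maximal orbit of $W$ by $c$. Then $e$ tends to $0$ at both ends of the orbit, so $c\mapsto c+e$ is a diffeomorphism of the parameter interval. Hence flowing each point $z$ along $W$ for time $e(z)$ defines a diffeomorphism $\Psi$. We note that $|e|\le\frac12\min(c,1-c)$.

Fix $c$ and let $W^s$ be the flow. The map $(w,t,s)\mapsto W^s(w,t,c)$ pulls $\omega$ back to $c\,d\alpha+ds\wedge dt$. On the graph $s=e$ this form is $c(d\alpha-dk\wedge dt)$, whose kernel is spanned by $\partial_t+X_k$.
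\end{proof}

\subsection{A volume filling family of hypersurfaces}\label{sec22}

From now on $\dim M=4$. We use Opshtein's singular polarizations, which extend Biran's decomposition \cite{Bi} to irrational classes.

\begin{theorem}[Donaldson \cite{Do}, Opshtein {\cite[Theorem 2 and its proof]{Op}}]\label{pol}
There are closed symplectic surfaces $\Sigma_i\subset M$, meeting only in positive transverse double points, and numbers $\rho_i>0$ with $[\omega]=\sum\rho_i\,\mathrm{PD}[\Sigma_i]$. Each $\Sigma_i$ is a Donaldson surface dual to a large multiple of a rational class close to $[\omega]$. In particular it is connected, and $\Sigma_i\cdot\Sigma_j>0$ for all $i,j$.
\end{theorem}

We may add a parallel copy of any $\Sigma_i$, namely the graph of a small normal section with positive zeros, and share $\rho_i$ between the two copies. So we may assume that there are at least two surfaces. Let $q=(\Sigma_i\cdot\Sigma_j)$. Modulo $2$, the diagonal of a symmetric matrix is orthogonal to its kernel, and so lies in its image. Thus there are $m_j\in\{1,2\}$ with $\sum_jq_{ij}m_j\equiv q_{ii}\pmod 2$ for all $i$. After taking $m_j$ copies of $\Sigma_j$, every surface contains an even number of double points. The dual graph of $\Sigma=\bigcup\Sigma_i$ is connected, so it now has an Euler circuit.

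After an isotopy \cite[Lemma 2.3]{Go}, the branches at each double point are the coordinate axes of a Darboux chart. By the symplectic neighborhood theorem, a neighborhood of $\Sigma_i$ has a Hamiltonian circle action which rotates the normal discs and is standard in these charts. Let $p_i\le\rho_i$ be its Hamiltonian, with period $1$ and with $p_i=\rho_i$ on $\Sigma_i$.

The formula for $[\omega]$ gives a primitive $\lambda$ of $\omega$ on $M\setminus\Sigma$ whose integral over each orbit of $X_{p_i}$ is $p_i$. Near a double point, say of $\Sigma_1$ and $\Sigma_2$, it differs from $p_1d\theta_1+p_2d\theta_2$ by an exact form, which we cut off and subtract. The function $\lambda(X_{p_i})-p_i$ now vanishes near the double points and has mean zero on each orbit. It is therefore the derivative along $X_{p_i}$ of a function vanishing near the double points. Subtracting another exact form, we get $\lambda(X_{p_i})=p_i$ near $\Sigma_i$.

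The Liouville flow of $\lambda$ multiplies $p_i$ by $e^t$, so it moves towards $\Sigma$ and is complete in backward time. Let $U\subset M\setminus\Sigma$ be the open set of points which reach $\Sigma$. The rest of $M\setminus\Sigma$ is compact and invariant under a flow which expands volume. Hence $U$ has full measure. We extend the $p_i$ and $\theta_i$ along the flow by homogeneity.

Next we define a function $c\colon U\to(0,1)$. On the trajectories which reach $\Sigma_i$ away from the double points, put $c=p_i/\rho_i$. At a double point this gives $\max(p_1/\rho_1,p_2/\rho_2)$, whose levels have corners. To round them, let
\[u_1(y)=\min(\rho_2,\rho_1-y)\]
and let $(y_-,y_+)$ be a short interval centered at $\rho_1-\rho_2$. Choose a smooth function $u^*$ which equals $u_1$ outside this interval and has negative second derivative inside. We require that, at small distance $s$ from an endpoint, the slopes of $u^*$ and $u_1$ differ by $e^{-1/s}$. Let $\tilde u_c$ be obtained by shrinking the graph of $u^*$ towards the corner by the factor $1-c$, and put
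\[u_c=c\,\tilde u_c+(1-c)u^*,\qquad\sigma_c=-u_c' .\]
Then $\partial_cu_c\ge0$ and $u_c\to u_1$ as $c\to1$. The number $u_c+y\sigma_c$ is a convex combination of $u_c$ and $u_c+y$, which are close to $\rho_2$ and $\rho_1$, so it is bounded away from $0$. Therefore the curves
\[(p_1-p_2,\;p_2)=c\,(y,\;u_c(y))\]
are transverse to the rays from the origin and move strictly outwards as $c$ increases. They define $c$ on the rest of $U$. It is a proper submersion, and it extends continuously to $M$ with values $0$ and $1$ on $M\setminus U$.

Thus $U$ consists of pieces of two kinds.
\begin{enumerate}
\item For each $i$ there is a piece $Y_i\times(0,1)$ on which $\lambda=c\alpha_i$. Here $Y_i\to B_i$ is a circle bundle whose fibers are the orbits of $X_c$. The base $B_i$ is $\Sigma_i$ with a disc removed at each double point, and $d\alpha_i$ descends to an area form on it.
\item For each double point there is a \emph{neck} $\{y_-<y<y_+\}$. With $x=\theta_1$ and $\vartheta=\theta_1+\theta_2$ in $\R/\Z$, we have
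\[\lambda=c\,(y\,dx+u_c\,d\vartheta),\qquad X_c=\frac{\partial_\vartheta+\sigma_c\partial_x}{u_c+y\sigma_c+c\,\partial_cu_c}.\]
These coordinates extend to collars in the two adjacent pieces.
\end{enumerate}

\subsection{A surface of section}

We first describe a disc with a slit. In the plane with area form $dy\wedge dx$, let
\[V=(1-\nu'(y))\,x\,\partial_x+\nu(y)\,\partial_y,\qquad S=\{x^2+\nu(y)^2<h^2\}.\]
Here $\nu=0$ on $[0,L]$, $0<\nu'\le\frac12$ elsewhere, and $\nu'=\frac12$ outside a small neighborhood of $[0,L]$. The field $V$ has divergence $1$ and is transverse to $\partial S$. Its backward flow contracts $S$ to the slit $\{0\}\times[0,L]$.

Let $A_2$ be $S$ with the slit removed. Define $v$ by $Vv=v$ and $v=h$ on $\partial S$, so that $v=|x|$ over $[0,L]$. The Hamiltonian flow of $v$ commutes with $V$, so all its orbits have the same period $\ell$. Using $v$ and the time along this flow as coordinates, we identify
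\[A_2=(0,h)\times\R/\ell\Z .\]
We again call these coordinates $(x,y)$. Over $[0,L]$ they agree with the planar ones up to a map $(x,y)\mapsto\pm(x,y)+\text{const}$. We call two charts related in this way \emph{compatible}.

Let $A_1$ be the disjoint union of one annulus $\R/\Z\times(y_-,y_+)$ for each neck.

\begin{lemma}\label{section}
For suitable $h<\frac1{10}$ and $L$, one can glue $S$ to $A_1$, along one band $(-h,h)\times(y_-,y_+)$ in each annulus and with compatible coordinates, so that the following holds. There is an injective immersion $(S\cup A_1)\times(0,1)\to U$ which respects $c$ and pulls $\lambda$ back to $c\alpha$, where $d\alpha=dy\wedge dx$ and $\alpha$ restricts to zero on the axis $\{x=0\}$ of $S$. On each level, almost every orbit of $X_c$ meets $S\cup A_1$. The return map is
\[T_1(x,y)=(x+\sigma_c(y),y)\ \text{ on }A_1,\qquad T_1=\mathrm{id}\ \text{ elsewhere}.\]
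\end{lemma}

\begin{proof}
Following the Euler circuit, we draw a curve on which $\lambda$ vanishes and which crosses each neck once. In $Y_i$ it is the horizontal lift of an embedded arc in $B_i$. In a neck and its collars it has $x$ and $\vartheta$ constant. Each arc in $B_i$, apart from the two end arcs, joins two boundary circles which have not been used before. So the arcs never separate $B_i$ and can be chosen disjoint. In each neck we take as section the annulus $\{\vartheta=\text{const}\}$ containing the curve, and we translate $x$ to vanish on the curve.

Thicken the arcs to disjoint thin strips, equal to $\{|x|<h\}$ in the collars. Cut the rest of $B_i$ into polygons and attach these to the strips one at a time, along single open edges. The enlarged strips are disjoint open discs whose union has full measure. Since the complement of the arcs is connected, we can distribute the area so that each arc joining two boundary circles bisects its strip.

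By Moser's argument, in the form given for open manifolds in \cite{GS}, each such strip is the image of a rectangle $(-h,h)\times(0,l)$ under an area preserving map which is standard in the collars and takes the axis to the arc. Its area determines $l$. In the same way the two end strips are images of the two ends of a disc $S$ as above. The strips and the bands together form $S$.

Finally, lift each strip to a section of $Y_i$ which is horizontal along the axis and agrees with $\{\vartheta=\text{const}\}$ in the collars. Almost every fiber of $Y_i$ meets this section exactly once, and the formula for $X_c$ gives the return map in the necks.
\end{proof}

Put $P=A_1\cup A_2$. We call the components of $A_1\cap A_2$ \emph{rectangles}. There are two in each neck, one on each side of the slit. A tangent vector to $P$ has components $(\xi,\eta)=(dx,dy)$, defined up to a common sign.

\subsection{Proof of Theorem \ref{auto}}

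\begin{proposition}\label{twist}
The function $c$ can be modified away from the section, remaining a proper submersion with the same limits at $M\setminus U$, so that the return map becomes $g_c=T_1T_2$, where
\[T_2(x,y)=(x,y+\tau_c(x))\ \text{ on }A_2,\qquad T_2=\mathrm{id}\ \text{ elsewhere}.\]
The following hold, locally uniformly in $c$.
\begin{enumerate}
\item $\sigma_c$ increases from $0$ to $1$ and $\tau_c$ from $-2\ell$ to $0$, both with positive derivative. Near each endpoint, the absolute difference from the limiting value is convex and vanishes to infinite order.
\item $|\partial_c\sigma_c|\le C\sigma_c'$ and $|\partial_c\tau_c|\le C\tau_c'$.
\item $\sigma_c'(y)\tau_c'(x)\ge10$ whenever $\frac14\le\sigma_c(y)\le\frac34$ and $|\tau_c(x)+\ell|\le\frac12\ell$.
\end{enumerate}
\end{proposition}

\begin{proof}
The return times exceed some $3t_0>0$. Flowing $S\times(0,1)$ along $X_c$ for times in $J=(t_0,2t_0)$ gives an open subset of $U$ of the form considered in Proposition \ref{susp}. We must generate $T_2$ by a small Hamiltonian.

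The circle action on $\{v\ge h/4\}$ extends over the disc $\{v\le h/4\}$. So there is a smooth function $\mu$ on $S$, equal to $v$ where $v\ge h/4$, whose flow has period $\ell$. Let $\tau^0$ equal $-2\ell$ on $[0,h/3]$ and $0$ on $[h/2,\infty)$, with positive derivative in between. Put $k^1=\int_\mu^h\tau^0$. As in \cite{BH} we rescale this Hamiltonian, here using the flow of $V$:
\[k^\delta=\delta\,k^1\circ V^{T},\qquad T=\log(1/\delta).\]
The time $1$ map of $k^\delta$ is the shear of $A_2$ by $\tau^0(x/\delta)$. Clearly $k^\delta=O(\delta)$ and $\partial_\delta k^\delta=O(1)$.

We claim that $Zk^\delta=O(\sqrt\delta)$. In planar coordinates $V^T(x,y)=(e^Tx/\phi_T'(y),\phi_T(y))$, where $\phi_T$ is the flow of $\nu$. Since $\nu'\le\frac12$, both $\phi_T'$ and $\phi_T''/\phi_T'=\int_0^T\nu''(\phi_s)\phi_s'\,ds$ are $O(e^{T/2})$. Hence $x\partial_xk^\delta=O(\delta)$ and $\partial_yk^\delta=O(\sqrt\delta)$. As $\alpha$ vanishes along the axis, $Z$ is tangent to the axis, and the claim follows.

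We also need a slight twist on the whole of $A_2$. Choose $\tau^*$ increasing from $-2\ell$ to $0$ on $(0,h)$ with positive derivative, such that
\[\tau^*+2\ell=e^{-1/x}\ \text{ near }0,\qquad-\tau^*=\sum_{j\,:\,x_j>x}\epsilon_j\,e^{-1/(x_j-x)}\ \text{ near }h,\]
where $x_j\uparrow h$ and $\epsilon_j>0$. Put $\tilde k^\delta=\int_v^h(\tau^*(s)-\tau^0(s/\delta))\,ds$. By homogeneity the derivatives of $v$ grow at most like powers of $1/v$, so $\tilde k^\delta$ is smooth across the slit. If the $\epsilon_j$ decay fast enough then $Z\tilde k^\delta$ is bounded, by a constant which remains valid when the later $\epsilon_j$ are decreased.

Take bump functions $\beta_1,\beta_2$ on $J$, of integral $1$ and supported in disjoint intervals, and set
\[k=\beta_1(t)\,k^{\delta(c)}+\beta_2(t)\,\varepsilon(c)\,\tilde k^{\delta(c)}.\]
This generates $T_2$ with $\tau_c=(1-\varepsilon)\tau^0(x/\delta)+\varepsilon\tau^*$. Choose first $\delta(c)>0$ and then $\varepsilon(c)\in(0,\frac1{10})$ small, with small derivatives, and tending to $0$ at both ends of $(0,1)$. Then Proposition \ref{susp} applies, and (3) holds if $\delta(c)$ is small enough. Near an endpoint, $\sigma_c$ and $\tau_c$ differ from their limits by a positive function of $c$ times a fixed convex function which is bounded by its own derivative in absolute value. This gives (1) and (2).

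It remains to extend $\Psi$ to $U$. If the series is truncated, then $k$ vanishes near $\partial S$ and $\Psi$ extends smoothly by the identity. Choose the $\epsilon_j$ successively so small that these extensions converge in $C^\infty$ on compact sets. Then $\Psi$ is a diffeomorphism of $U$, and we replace $c$ by $c\circ\Psi^{-1}$.
\end{proof}

In the same way we may assume that $g_c$ is smooth on the closed surface obtained by gluing the $B_i$ to $A_1$, in which $P$ is connected, invariant and of full measure. It is a linked twist map in the sense of Burton and Easton \cite{BE}, and we use the following criterion.

\begin{theorem}[Katok--Burns {\cite[Section 4]{KB}}]\label{KB}
Let $g$ be a smooth area preserving diffeomorphism of a closed surface, and let $P$ be a connected invariant open set with a continuous field of cones, each bounded by two distinct lines. Suppose that $Dg$ maps cones into cones, and that at almost every point some iterate maps the closed cone into the open one. Then $g|_P$ is ergodic.
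\end{theorem}

\begin{proof}[Proof of Theorem \ref{auto}]
The map $g_c$ preserves the cones $\xi\eta\ge0$, and does so strictly along any orbit on which both twists act. The rotation numbers of each twist are almost everywhere irrational, and each of its circles crosses a rectangle. So both twists act on almost every orbit, and $g_c$ is ergodic for every $c$. Hence so is the flow of $X_c$ on each level.

Let $G$ be a series of nondecreasing functions on $(0,1)$ with compactly supported derivatives, such that $G'>0$ everywhere. If the coefficients decay fast enough, then $H=G(c)$ extends to a smooth function on $M$, as small as we like, all of whose derivatives vanish on $M\setminus U$. Its regular levels are the levels of $c$.
\end{proof}

\section{Hyperbolicity}\label{sec3}

In this section we perturb the time $1$ map $f_0$ of $H$. The difficulty is that the twists are flat along the edges of the annuli, where an orbit can spend a long time. During that time the return map shears the energy and time directions. In Section \ref{sec31} we show that the expansion on the surface keeps up with this shear. In Section \ref{sec32} we deduce a cone condition which survives the perturbation, and in Section \ref{sec33} we study the resulting invariant manifolds. All constants are positive continuous functions of $c$.

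\subsection{Two dimensional estimates}\label{sec31}

\begin{lemma}\label{slow}
There is a constant $C_1$ with the following property. Suppose that $w$ and $g_c^nw$ lie in $\{\frac14\le\sigma_c\le\frac34\}\subset A_1$. Then $Dg_c^n$ takes each vector at $w$ with $\xi,\eta\ge1$ to a vector with $|\xi|+|\eta|\ge n/C_1$.
\end{lemma}

\begin{proof}
The orbit makes $2n$ moves, alternately vertical ($T_2$) and horizontal ($T_1$). We choose signs so that $\xi$ and $\eta$ stay positive. They are then nondecreasing.

Fix a small $r$ such that the convexity in Proposition \ref{twist}(1) holds within $2r$ of the edges of the annuli, and the moves there have size less than $r$, modulo the period. Call a move \emph{fast} if it takes place in the annulus being twisted, at distance at least $r$ from its edges. A fast move increases $\xi+\eta$ by at least a constant, and the last move is fast.

Divide the moves into blocks, each consisting of $m\ge0$ moves which are not fast followed by one which is. It suffices to show that a block increases $\xi+\eta$ by at least a constant times $m+1$. By linearity and positivity we may assume that it starts with $\xi=\eta=1$. It is then enough to show, for $m\ge2$, that it ends with $\xi+\eta$ at least a constant times $m$.

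Consider the points between two successive moves which are not fast. If such a point lies in a rectangle $(0,h)\times(y_-,y_+)$, then it lies in one of the four corner squares of side $r$. At the corners $(0,y_-)$ and $(h,y_+)$ both moves point away from the corner, and we call these squares \emph{sources}. At the other two corners both moves point towards it, and we call these squares \emph{sinks}. An orbit which leaves a sink travels along an edge of one annulus by moves of a constant size $s$ until it enters a source. (Across the slit this takes a single move.) A fast move can occur only after it leaves the source.

The same holds in backward time. So the block passes through one sink, one edge and one source. In the sink and in the source, the moves parallel to that edge have size at least $s$. Hence $m\le\text{const}/s$.

In the source, let $X,Y$ be the distances to the two sides. The moves are $X\mapsto X+\bar\sigma(Y)$ and $Y\mapsto Y+\bar\tau(X)$, where $\bar\sigma$ and $\bar\tau$ are convex on $(-\infty,2r]$ when extended by $0$. We claim that $s\xi$ is at least the size of the last horizontal move, and that $s\eta$ is at least the size of the last vertical move. This holds on entry, if we count the move before the entering one as $0$. Suppose that the last two moves were $\bar\sigma(Y_0)$ and $Y_1-Y_0$. After the next move $s\xi$ is at least
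\[\bar\sigma(Y_0)+\bar\sigma'(Y_1)(Y_1-Y_0)\ge\bar\sigma(Y_1).\]
Vertical moves are treated in the same way, and the claim follows. The final fast move has size at least $\min(\bar\sigma(r),\bar\tau(r))$. Thus the block ends with $\xi+\eta\ge\text{const}/s$.
\end{proof}

Fix a rectangle $Q=(0,h)\times(y_-,y_+)$. The next lemma describes part of the usual horseshoe of a linked twist map; compare \cite{De}.

\begin{lemma}\label{shoe}
The following objects exist and depend smoothly on $c\in(0,1)$.
\begin{enumerate}
\item A hyperbolic point $z_*\in Q$ of period $2$ for $g_c$, and a transverse homoclinic point $w_*\in A_1\setminus\overline{A_2}$ of its orbit. We have $g_c^{-1}w_*\in Q$ and $0.3\le\sigma_c(w_*)\le0.4$.
\item A graph $y=y^s(x,c)\in(y_-,y_+)$ over $[0,h]$ whose image under $T_1$ converges to the orbit of $z_*$ in forward time, staying in $\{\sigma_c\ge0.45\}$.
\item A graph $x=x^u(y,c)\in(0,h)$ over $[y_-,y_+]$ whose image under $T_2^{-1}$ does the same in backward time.
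\end{enumerate}
\end{lemma}

\begin{proof}
Given a sequence $m_j\in\{2,3\}$, consider the equations
\[\sigma_c(y_{j+1})=\frac{1+x_{j+1}-x_j}{m_j},\qquad\tau_c(x_j)=y_{j+1}-y_j-\ell .\]
They imply $g_c^{m_j}(x_j,y_j)=(x_{j+1},y_{j+1})$, since the intermediate points have $\frac13\le x\le\frac23+h$ and so lie outside $S$. Solving the first equation for $y_{j+1}$ and then the second for $x_j$ defines a map of $[0,h]^{\Z}$ to itself. As $y_+-y_-<\ell/2$, Proposition \ref{twist}(3) shows that this map contracts the supremum norm by a factor $\frac15$. So there is a unique solution. It is smooth in $c$, and the influence of $m_i$ on $x_j$ decays exponentially in $|i-j|$.

The sequence $m_j\equiv2$ gives $z_*$. Changing $m_0$ to $3$ gives the homoclinic point $w_*=g_c(x_0,y_0)$. The cones are strictly invariant along these orbits, which gives hyperbolicity and transversality. For (2), prescribe $x_0$, solve for the later terms with $m_j\equiv2$, and put $y^s=y_1$. For (3), prescribe $y_1$, solve for the earlier terms, and put $x^u=x_0$.
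\end{proof}

\subsection{The perturbation}\label{sec32}

Assume that $G'<t_0$. Flowing the section along $X_c$ for times $0\le t<G'(c)$ gives a subset of $M$ which meets almost every orbit of $f_0$. We identify it with
\[\X=\{(w,t,c)\mid w\in P,\ t\in\R/G'(c)\Z,\ 0<c<1\},\qquad\omega=d(c\alpha)+dc\wedge dt .\]
The first return map of $f_0$ is the diffeomorphism
\[F_0(w,t,c)=(g_cw,\;t-R(w,c),\;c),\]
where $R$ is the return time of $X_c$. It is the composition of symplectic lifts of $T_2$ and $T_1$, which we denote by the same letters.

The map $F_0^2$ preserves the cylinder $N=\{w=z_*(c)\}$ and acts on it by a rotation $\Theta$ of each circle $\{c=\text{const}\}$. After multiplying $G$ by a generic constant, Fubini's theorem lets us assume that this rotation is irrational for almost every $c$.

For a tangent vector $v$ to $\X$, let $\xi,\eta,\gamma,\zeta$ be the values of $dx$, $dy$, $dc$ and $\alpha+dt$, where $0\le t<G'(c)$. Put $\|v\|=|\xi|+|\eta|$. Under $DF_0$ these components become $\hat\xi,\hat\eta,\gamma,\hat\zeta$, where
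\begin{gather}
\hat\eta=\eta+\tau_c'\xi+(\partial_c\tau_c)\gamma,\qquad\hat\xi=\xi+\sigma_c'\hat\eta+(\partial_c\sigma_c)\gamma,\label{lin}\\
|\hat\zeta-\zeta|\le C(\tau_c'|\xi|+\sigma_c'|\hat\eta|+|\gamma|).\label{lin2}
\end{gather}
The terms belonging to a twist are read as $0$ outside its annulus, and $C$ is at least the constant of Proposition \ref{twist}(2).

To check \eqref{lin2}, put $K=c\int_x^h\tau_c$. Over $A_2$, the lift of $T_2$ and the time $1$ map of $K$ are symplectic and have the same $w$-- and $c$--components. So they differ by a shift of $t$ depending only on $c$. The field $X_K$ preserves $x$ and $c$, and
\[\mathcal L_{X_K}(\alpha+dt)=-c\,(\partial_c\tau_c)\,dx+(\partial_c^2K)\,dc .\]
The same computation applies to $T_1$. Outside the annuli, and when $t$ is reduced modulo $G'(c)$, the form changes by a bounded multiple of $dc$. This proves \eqref{lin2}.

Let $\OO$ be a thin neighborhood of the cylinder $N'=\{w=w_*(c)\}$, invariant under translation in $t$. We take its closure to lie over $\{\frac14<\sigma_c<0.45\}\setminus\overline{A_2}$ and to miss the other points of the homoclinic orbit. We also require that both shears of a step ending in $\OO$ be bounded above and below by positive constants. On $\OO$ consider the open cones
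\[\CC=\bigl\{\xi\eta>0,\ \ \min(|\xi|,|\eta|)>\kappa\|v\|,\ \ 2C|\gamma|<\kappa\|v\|,\ \ |\zeta|<\kappa'\|v\|\bigr\}.\]

\begin{lemma}\label{cone}
For suitable $\kappa,\kappa'$ there are closed cones $\CC'\subset\CC\cup\{0\}$, defined by the same inequalities with stricter constants, such that the first return map of $F_0$ to $\OO$ takes $\CC$ into $\CC'$ and multiplies $\|v\|$ by at least $1+\kappa$. Until the return, $\xi\eta$ stays positive and $|\xi|,|\eta|$ do not decrease.
\end{lemma}

\begin{proof}
Let $v\in\CC$ with $\xi,\eta>0$, so that $\xi,\eta>2C|\gamma|$. By \eqref{lin} and Proposition \ref{twist}(2), the increments of $\eta$ and $\xi$ lie between $\frac12$ and $\frac32$ times $\tau_c'\xi$ and $\sigma_c'\hat\eta$ respectively. This gives the last assertion.

Suppose that the orbit returns after $n$ steps, with image vector $v_n$. The last step alone gives $\min(\xi_n,\eta_n)\ge2\kappa\|v_n\|$ and $\|v_n\|\ge(1+\kappa)\|v\|$, for some $\kappa$ depending only on the bounds for its shears. As $\gamma$ is constant, the condition on $\gamma$ improves by the factor $1+\kappa$.

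The pair $(\xi-C|\gamma|,\eta-C|\gamma|)$ grows at least as fast as a solution of \eqref{lin} with $\gamma=0$, and both its entries start above $C|\gamma|$. So Lemma \ref{slow} gives $nC|\gamma|\le C_1\|v_n\|$. Summing \eqref{lin2}, we get
\[|\zeta_n|\le|\zeta|+2C\|v_n\|+nC|\gamma|\le\Bigl(\frac{\kappa'}{1+\kappa}+2C+C_1\Bigr)\|v_n\|.\]
The coefficient is less than $\kappa'$ when $\kappa'$ is large.
\end{proof}

The inverse twists have the same form after reflecting one coordinate. So Lemmas \ref{slow} and \ref{cone} also hold for $F_0^{-1}$, with cones on which $\xi\eta<0$.

Near each of $z_*$ and $w_*$ choose Darboux coordinates $(a,b)$ for $c\,d\alpha$, smoothly in $c$, in which the unstable curve is $\{b=0\}$ and the stable curve is $\{a=0\}$. The closed form $\omega-da\wedge db-dc\wedge dt$ involves only $(w,c)$ and vanishes on the levels of $c$. Hence, after adding to $t$ a function of $(w,c)$ which vanishes at $a=b=0$, we have
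\begin{equation}\label{darboux}
\omega=da\wedge db+dc\wedge dt
\end{equation}
near $N$ and near $N'$.

Near $N'$ consider the Hamiltonian
\[\chi(a,b,c)\,\varepsilon_1(c)\,\beta\bigl(t/G'(c)\bigr).\]
Here $\beta$ is a nonzero bump function on $(0,1)$, the cutoff $\chi$ has thin support and equals $1$ near $a=b=0$, and $\varepsilon_1>0$ is a locally finite sum of bump functions. If their coefficients are small enough, this Hamiltonian extends by zero to a smooth function on $M$, as small as we like. We take them so small that its time $1$ map $\psi$ also has the following properties.
\begin{enumerate}
\item[(A)] The support of $\psi$ in $\X$ lies in $\OO$. Its derivative takes $\CC'$ into $\CC\cup\{0\}$ and multiplies $\|v\|$ there by at least $(1+\kappa)^{-1/2}$. The corresponding statement holds for $\psi^{-1}$ and the backward cones.
\item[(B)] Near $N'$ we have $\psi(a,b,t,c)=(a,b,\psi_0(t,c))$. The function $c\circ\psi_0^{-1}-c$ takes both signs on every circle $\{c=\text{const}\}$.
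\end{enumerate}
For (B), consider one point where $\beta'>0$ and one where $\beta'<0$.

We define
\[f=f_0\circ\psi .\]
This is a Hamiltonian diffeomorphism close to the identity. Its first return map to $\X$ is $F=F_0\circ\psi$.

\subsection{Invariant manifolds}\label{sec33}

An orbit of $F$ which avoids $\OO$ is an orbit of $F_0$. Since every $g_c$ is ergodic, almost every orbit meets $\OO$, and hence visits some compact part of it with positive frequency. By Lemma \ref{cone} and (A), each such visit expands $\|v\|$ and contracts the Hilbert projective metric of the cone by a definite factor, and the other visits do not undo this. Therefore, almost everywhere, the largest Lyapunov exponent of $f$ is positive and simple, and over $\OO$ its Oseledets line lies in $\CC'$. Likewise the smallest exponent is negative and simple.

We use the following facts from Pesin theory; see \cite[Chapters 7 and 8]{BP}. There is an invariant set of \emph{regular} points of full measure. Through each regular point $z$ passes an immersed curve $W^s(z)$, tangent to the Oseledets line of the smallest exponent and exponentially contracted by $f$. The regular set is a countable union of Pesin blocks, on each of which the local curves vary continuously. The holonomy along the local curves of a block, between nearby smooth transversals, is absolutely continuous, and its Jacobian tends uniformly to $1$ as the transversals approach each other in $C^2$. A set of full measure meets almost every $W^s(z)$ in a set of full length. The same holds for the curves $W^u(z)$ of the largest exponent. Since $F$ is locally an iterate of $f$, we may regard all these curves as lying in $\X$.

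In the chart \eqref{darboux} near $N$, put $\mathcal W^u=\{b=0\}$ and $\mathcal W^s=\{a=0\}$.

\begin{proposition}\label{cross}
For almost every $z$, some iterate of $W^u(z)$ meets $\mathcal W^s$ transversally, and some iterate of $W^s(z)$ meets $\mathcal W^u$ transversally.
\end{proposition}

\begin{proof}
We may assume that $z\in\OO$. Let $\Gamma\subset W^u(z)$ be a short arc whose image under $\psi$ is tangent to $\CC$. Its forward images, including those between $T_2$ and $T_1$, project to curves in $P$ with $\xi\eta>0$. Almost every point of $\Gamma$ returns to $\OO$ with positive frequency, and $\|v\|$ tends to infinity along its orbit. As $\OO$ lies over $A_1$, the integral of $|dx|+|dy|$ over the part of $F^j\Gamma$ above $A_1$ is unbounded in $j$.

We claim that some $F^j\Gamma$ crosses a rectangle from side to side. A component of the part above $A_1$ which contains no endpoint of the curve runs from $y_-$ to $y_+$. It is the image under $T_1$ of another such arc, so $x$ varies along it by at least $1$. If there is no such component, then there are at most two components, and for suitable $j$ the variation of $x$ along one of them exceeds $1$. In either case the arc crosses one of the two rectangles of its neck.

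This crossing is not affected by $\psi$. Its image under $T_2$ winds twice around $A_2$, and so crosses $Q$ from bottom to top. By the intermediate value theorem it meets the hypersurface $\{y=y^s(x,c)\}$. By Lemma \ref{shoe}(2), the forward orbit of this hypersurface avoids $\OO$ and enters $\mathcal W^s$. Along that orbit $\xi$ and $\eta$ stay bounded for vectors tangent to the hypersurface, whereas they grow exponentially for the tangent to our curve. So the intersection is transverse.

For $W^s(z)$ the same argument gives a side to side crossing of some rectangle after an application of $T_1^{-1}$. Its image under $T_2^{-1}$ crosses the rectangle adjacent to $Q$ from bottom to top. Applying $T_1^{-1}$ again gives a side to side crossing of $Q$, which meets $\{x=x^u(y,c)\}$. We conclude by Lemma \ref{shoe}(3).
\end{proof}

\section{Ergodicity}\label{sec4}

We now prove Theorem \ref{main}. Fix a continuous function on $M$, and let $\varphi^+$ and $\varphi^-$ be its forward and backward Birkhoff averages under $f$. They agree almost everywhere. Moreover $\varphi^+$ is constant along each $W^s(z)$, and $\varphi^-$ is constant along each $W^u(z)$.

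Let $J^+$ be an interval such that $\{\varphi^+\in J^+\}$ has positive measure. Call a point of a hypersurface \emph{good} if it is a transverse intersection with $W^s(z)$, for some regular $z$ with $\varphi^+(z)\in J^+$. This notion is invariant under $F$. Let $\Lambda^+$ be the set of good points of $\mathcal W^u$. It has positive measure, by Proposition \ref{cross} and absolute continuity.

Near $N$ the map $\Phi=F^2$ equals $F_0^2$, so it preserves $c$ and commutes with translation in $t$. It preserves the characteristics of $\mathcal W^s$, which are the $b$--lines. Hence on $\mathcal W^s$ it acts on $(t,c)$ by $\Theta$.

Fix a compact interval $I\subset(0,1)$. Let $N_I$ be the part of $N$ over $I$, and choose $r>0$ small enough that the chart contains $[-r,r]^2\times N_I$. Put $D=[-r,r]\times N_I\subset\mathcal W^u$. Let $Y=\{b=b_0(a,c)\}$ be a hypersurface in the chart, defined for $a$ near $0$ and $c\in I$. By the inclination lemma for the family of surface maps $g_c^2$, the image $\Phi^nY$ contains, for large $n$, a graph
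\[Y_n=\{b=b_n(a,c),\ |a|\le r\},\qquad b_n\to0\ \text{ in }C^3 .\]
Its characteristics are given by $dc=0$ and $dt=\partial_cb_n\,da$. We parametrize $Y_n$ by $D$, assigning to $(a,t,c)$ the point with first coordinate $a$ on the characteristic which has coordinates $(t,c)$ at $a=0$. These parametrizations converge in $C^2$ to the inclusion of $D$. Let $\Lambda_n\subset D$ correspond to the good points of $Y_n$.

\begin{lemma}\label{transfer}
The measure of $(\Lambda^+\cap D)\setminus\Lambda_n$ tends to $0$.
\end{lemma}

\begin{proof}
Up to a set of small measure, $\Lambda^+\cap D$ is a finite union of compact subsets $K$ of the interior of $D$, each of which has an iterate lying on the local curves of one Pesin block. For large $n$ the holonomy along these curves maps $K$ into $\Lambda_n$. It converges uniformly to the identity and its Jacobian tends to $1$. So the image of $K$ lies in a small neighborhood of $K$ and has almost the same measure as $K$. It therefore covers all but a small part of $K$.
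\end{proof}

Let $m^+(t,c)$ be the length of $\{a\mid(a,t,c)\in\Lambda^+\cap D\}$. As $\Theta$ is irrational on almost every circle, the mean ergodic theorem gives
\begin{equation}\label{mean}
\lim_{n\to\infty}\frac1n\sum_{j<n}\int_{N_I}(m^+\circ\Theta^j)\,m=\int_{N_I}\overline{m^+}\,m
\end{equation}
for every bounded function $m$, where the bar denotes the average over $t$.

Let $\E$ be the set of $c$ for which $\Lambda^+$ meets the level $c$ in a set of positive area. Since $\Lambda^+$ is invariant under $\Phi^{-1}$, we have $\overline{m^+}>0$ exactly over $\E\cap I$. The next lemma is where the perturbation is used.

\begin{lemma}\label{levels}
The set $\E$ has full measure in $(0,1)$.
\end{lemma}

\begin{proof}
Take a thin strip of the hypersurface $\{b=0\}$ near $N'$. Its backward orbit avoids $\OO$ and enters $\mathcal W^u$. By (B), the map $\psi$ preserves this hypersurface near $N'$ and acts on its characteristics by $\psi_0$. So a forward iterate of the strip contains a hypersurface $Y$ as above. The characteristic of $Y$ with coordinates $(t,c)$ at $a=0$ comes from a level $e(t,c)$ of $\mathcal W^u$. Up to a rotation of each circle, $e$ is the function $c\circ\psi_0^{-1}$.

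Let $B=\{(t,c)\in N_I\mid e(t,c)\notin\E\}$. By the definition of $\E$, almost no point on the characteristics of $Y$ through $B$ is good. Their images in $Y_n$ correspond to $[-r,r]\times\Theta^nB$. Hence Lemma \ref{transfer} gives $\int_Bm^+\circ\Theta^n\to0$. By \eqref{mean}, the part of $B$ over $\E$ has measure zero.

As $I$ was arbitrary, for almost every $c\in\E$ we have $e(t,c)\in\E$ for almost every $t$. A smooth function of one variable maps null sets to null sets, so $\E$ contains almost all of the range of $e(\cdot,c)$. By (B) and continuity, this range contains an interval around $c$ whose radius is locally bounded below. Since $\E$ has positive measure and $(0,1)$ is connected, $\E$ has full measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The entropy of $f$ is positive by Pesin's formula, as its largest exponent is positive almost everywhere. Suppose that $f$ is not ergodic. Then for some continuous function there are disjoint intervals $J^+$ and $J^-$ such that both sets $\{\varphi^\pm\in J^\pm\}$ have positive measure. Define $\Lambda^-\subset\mathcal W^s$ and $m^-$ as above, using $J^-$, the curves $W^u(z)$ and the map $F^{-1}$. Lemmas \ref{transfer} and \ref{levels} apply to them as well, since $c\circ\psi_0-c$ also takes both signs on every circle. Thus $\overline{m^+}$ and $\overline{m^-}$ are positive almost everywhere on $N_I$.

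Let $n$ be large and $(a,b,t,c)\in[-r,r]^2\times N_I$. There is a unique orbit segment $z,\Phi z,\dots,\Phi^nz$ in the chart such that $z$ has last coordinates $(b,t,c)$ and $\Phi^nz$ has first coordinate $a$. The map $(a,b,t,c)\mapsto z$ is a diffeomorphism onto its image.

For fixed $b$, apply Lemma \ref{transfer} to $Y=\{b=\text{const}\}$. The characteristics of $Y$ are the $a$--lines, so $\Phi^nz\in Y_n$ has parameter $(a,\Theta^n(t,c))$. For fixed $a$, apply the backward version of the lemma to $\{a=\text{const}\}$. There $z$ has parameter $(b,t+o(1),c)$, with a shift independent of $t$, and this shift is negligible because translations are continuous in $L^1$. By dominated convergence, outside a set of parameters whose measure tends to $0$ we have
\[(a,\Theta^n(t,c))\in\Lambda^+\ \Longrightarrow\ \varphi^+(z)\in J^+,\qquad(b,t,c)\in\Lambda^-\ \Longrightarrow\ \varphi^-(z)\in J^- .\]
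The parameters satisfying both hypotheses form a set of measure $\int_{N_I}(m^+\circ\Theta^n)\,m^-$. By \eqref{mean} this does not tend to $0$. So for some $n$ we obtain a set of positive volume on which $\varphi^+\ne\varphi^-$, contradicting Birkhoff's theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ball}]
In $\mathbb{CP}^2$ take $\Sigma$ to be the union of the three coordinate lines, with equal weights. The complement of one line is the open ball. The Hamiltonians generating $f_0$ and $\psi$ are constant to infinite order along this line, so they define smooth functions on the closed ball which are constant to infinite order along its boundary.
\end{proof}

\begin{remark}[Stronger properties]
We have not shown that $f$ is mixing, and we do not know whether its two central exponents vanish. The proof uses the invariance of the sets $\{\varphi^\pm\in J^\pm\}$, so it does not apply directly to the Pinsker algebra. It would be interesting to know whether $f$ can be made Bernoulli, as in Katok's theorem for surfaces.
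\end{remark}

\end{document}
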